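\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GR}{\Gamma_{\R}}
\newcommand{\GC}{\Gamma_{\C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cW}{\check{\mathcal{W}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\dx}{d^{\times}}
\newcommand{\ab}{\Bigl(\frac{|a|}{|b|}\Bigr)}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Higher weight on $GL(n)$: The cusp forms}
\author{Claude}
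\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Buttcane's explicit description of the $GL(3)$ cusp forms to $GL(n)$ for every $n$. For every irreducible generic representation of $GL(n,\R)$, we evaluate the Jacquet integral at the minimal $K$-type, constant included, as a finite sum of Mellin--Barnes integrals. We prove that the $GL(n)\times GL(n-1)$ and $GL(n)\times GL(n)$ Rankin--Selberg integrals of these functions equal the $L$-factors whenever the weights interlace. This gives the exact norm of every minimal-weight Hecke cusp form for $GL(n,\Z)$, and a cuspidal spectral expansion over all $K$-types with explicit constants. The main tool is an elementary kernel that adds a discrete series block, passing from $GL(n-2)$ to $GL(n)$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Bu}, Buttcane classified the minimal-weight cusp forms on $SL(3,\Z)\backslash PSL(3,\R)$, evaluated their Jacquet integrals, and built from them a spectral expansion running over all $K$-types (theorems 3, 5 and 6 there). The goal of this paper is to do the same on $GL(n)$, and to determine the normalization of the forms as well. The Whittaker functions are given in theorem \ref{thm:Whitt} and corollary \ref{cor:MB}, the minimal-weight forms in theorem \ref{thm:Min}, and the spectral expansion in theorem \ref{thm:Spec}.

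The obstacle in higher rank is the Whittaker function. A generic representation of $GL(n,\R)$ is induced from characters and from discrete series of $GL(2,\R)$. When only characters occur, there are explicit formulas for all $n$, due to Stade \cite{St90,St01} and Ishii--Stade \cite{IS} in the spherical case and to Ishii--Oda \cite{IO} in general. With discrete series present, the minimal $K$-type was treated by Miyazaki \cite{Mi} for $n=3$ and by Hirano, Ishii and Miyazaki \cite{HIM4} for $n=4$, mainly through differential equations. Chen and Cheng \cite{CC} have a propagation formula that adds one character to a given representation. Humphries \cite{Hu} allows any number of discrete series, but works at the newform $K$-type, which in general is not the minimal one. To our knowledge, no formula was available at the minimal $K$-type once there are three discrete series blocks, and so none for the cohomological representations with $n\ge6$. Theorem \ref{thm:Whitt} covers every case.

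To normalize a cusp form one needs Stade's formula for the Mellin transform of a product of two Whittaker functions. Stade \cite{St01,St02} proved it in the spherical case, and Ishii and Miyazaki \cite{IM} at the minimal $K$-types of the principal series. Discrete series blocks have been handled for $n\le 3$; see \cite{HIM3,BuW}. For cohomological representations of $GL(n)\times GL(n-1)$, non-vanishing at the critical points is due to Sun \cite{Sun}, and the period relations to Li, Liu and Sun \cite{LLS}. Theorem \ref{thm:Stade} evaluates the integral for all $s$ and all pairs with interlacing weights.

Theorems \ref{thm:Whitt} and \ref{thm:Stade} are the substance of the paper; the global statements follow from them by standard arguments. The constant in theorem \ref{thm:Spec} is the one expected from the inner product formula of \cite[appendix A]{FLO}.

Several ideas in the proof are borrowed. We use Jacquet's Godement sections \cite{J09} and the companion integral of \cite{IM}, whose spherical case is the Baxter operator of \cite{GLO}. The shape of the induction in section \ref{sect:Down} also comes from \cite{IM}. As in \cite{Hu}, a discrete series block costs two such sections, and as in \cite{HIM3,HIM4}, we describe the $K$-type by generators instead of a basis. The new step is to choose the two Schwartz functions together, as a partial Fourier transform of one pluriharmonic polynomial (in the sense of \cite{KV}) times a Gaussian. The integral over the intermediate group can then be done exactly, and what remains is a matrix-valued form of Stade's kernel \cite{St90} with Bessel functions of index $\frac12$. This choice was suggested by the minimal $K$-type of the Speh representation of $GL(2n-2,\R)$; compare the use of Speh representations as kernels in \cite{GS}.

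The external results we need are collected in theorem \ref{thm:ext}. The global statements are for level one. They do not assume temperedness, and they give no progress towards it.

\section{Some notation}

Let $G_n=GL(n,\R)$ and $K_n=O(n)$. Let $U_n$ and $\bar U_n$ be the upper and lower unipotent subgroups, and $A_n$ the group of positive diagonal matrices. We write $|g|=|\det g|$, $a^\mu=\prod a_j^{\mu_j}$, $y_j=a_j/a_{j+1}$ and $\rho_j=\frac{n+1}2-j$. The measure on $\R^+$ is $\dx t=2\,dt/t$, and $\dx a=\prod\dx a_j$. On $G_n$ we use $dg=a^{-2\rho}du\,\dx a\,dk$ for $g=uak$, where $dk$ has mass one. Put
\[ \GR(s)=\pi^{-s/2}\Gamma(s/2),\qquad \GC(s)=\GR(s)\GR(s+1)=2(2\pi)^{-s}\Gamma(s), \]
and $e(x)=e^{2\pi ix}$, $\psi(u)=e(\sum u_{j,j+1})$. For a real matrix $X$ of any size, $\varphi_0(X)=\exp(-\pi\sum X_{jk}^2)$. Vectors are rows unless stated otherwise, and $\dagger$ is the conjugate transpose.

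For a finite-dimensional unitary representation $\tau$ of $K_n$ and $\mu\in\C^n$, the matrix-valued Jacquet--Whittaker function is
\[ W^\tau(g,\mu)=\int_{U_n}f^\tau(ug,\mu)\overline{\psi(u)}\,du,\qquad f^\tau(\bar uak,\mu)=a^{\mu-\rho}\tau(k). \]
We have absorbed the long Weyl element into $f^\tau$, so the coordinates of $\mu$ are reversed relative to \cite{Bu}. On $A_n$ we use
\[ \W^\tau(a,\mu)=a^{-\rho}W^\tau(a,\mu),\qquad \cW^\tau(a,\mu)=\W^\tau(a,\bar\mu)^\dagger. \]
These two functions make sense for representations $\tau$ of $SO(n)$ as well.

A \emph{weight} for $G_n$ is a sequence of integers $\kappa_1\ge\dots\ge\kappa_r\ge0$ with $\sum n_j=n$, where $n_j=2$ if $\kappa_j\ge2$ and $n_j=1$ otherwise. Divide the coordinates into blocks, starting from the end: block $j$ consists of the $n_j$ coordinates ending at $p_j=n_j+\dots+n_r$. Given $\nu\in\C^r$, we attach to block $j$ a representation $\sigma_j$, coordinates of two vectors $\mu=\mu(\nu)$ and $\delta$, and a vector $z_j\in\C^n$:
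\[ \begin{array}{c|c|c|c|c}
n_j&\sigma_j&\mu&\delta&z_j\\ \hline
1&\sgn^{\kappa_j}|\cdot|^{\nu_j}&\nu_j&\kappa_j&e_{p_j}\\
2&D_{\kappa_j}\otimes|\cdot|^{\nu_j}&\bigl(\nu_j-\frac{\kappa_j-1}2,\nu_j+\frac{\kappa_j-1}2\bigr)&(\kappa_j,0)&e_{p_j-1}\pm ie_{p_j}
\end{array} \]
Here $D_d$ is the discrete series of weight $d$, trivial on $\R^+$. Let $\sigma=\sigma(\kappa,\nu)$ be the representation induced from the $\sigma_j$ on the lower parabolic subgroup, and let $\tilde\sigma=\sigma(\kappa,-\nu)$.

Concretely, put $\Sigma^\tau=2^{-n}\sum_\epsilon\epsilon^\delta\tau(\epsilon)$, summed over the diagonal sign matrices $\epsilon$. As $\tau$ varies and $v$ runs over the row space of $\Sigma^\tau$, the entries of $vf^\tau(\cdot,\mu)$ span the $K_n$-finite vectors of a principal series $\mathcal P(\mu)$. The subrepresentation $\sigma\subset\mathcal P(\mu)$ is obtained by restricting $v$ to the subspace $\mathcal V^\tau$ in which, for each block with $n_j=2$, only $SO(2)$-weights of absolute value at least $\kappa_j$ occur.

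The factor $L(s,\sigma\times\sigma')$ is symmetric in $\sigma,\sigma'$ and multiplicative over the blocks. For $\kappa_j\ge\kappa_k'$,
\[ L(s,\sigma_j\times\sigma'_k)=\begin{cases}\GR(s+\nu_j+\nu_k'+\kappa_j-\kappa_k')&\text{if }n_j=1,\\ \prod_t\GC\bigl(s+\nu_j+\frac{\kappa_j-1}2+\mu_t'\bigr)&\text{if }n_j=2,\end{cases} \]
where $t$ runs over block $k$ of $\sigma'$. We write $L(s,\sigma)$ when $\sigma'$ is the trivial character of $G_1$.

\section{The main results}

Let $\Gamma=GL(n,\Z)$, $n\ge2$, and give $\X=\Gamma\R^+\backslash G_n$ the quotient of $dg$ by the counting measure and $\dx t$. Let $\mathcal S_n$ be the set of cuspidal automorphic representations $\phi$ of $PGL(n)$ over $\mathbb Q$ that are unramified at every prime. Write $\lambda_\phi(m)$, $m\in\mathbb N^{n-1}$, for the Hecke eigenvalues, and put $\tilde m=\diag(m_1\cdots m_{n-1},\dots,m_1,1)$ and
\[ \F_\phi W(g)=\sum_{\gamma\in U_{n-1}(\Z)\backslash GL(n-1,\Z)}\ \sum_m\lambda_\phi(m)\,\tilde m^{-\rho}\,W\bigl(\tilde m\diag(\gamma,1)g\bigr). \]

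\begin{thm}\label{thm:ext}\
\begin{enumerate}
\item The Jacquet integral converges absolutely for $\Re\mu_1<\dots<\Re\mu_n$. It extends to an entire family of continuous Whittaker functionals on the principal series. Locally uniformly in $\mu$, there is a $C$ such that $W^\tau$ and its right derivatives are $\ll_N a_n^{\Re\sum\mu_j}\prod y_j^{-C}(1+y_j)^{-N}$ on $A_n$, for every $N$.

Suppose $v\tau(k)=e^{im\theta}v$ for the rotations $k=\left(\begin{smallmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{smallmatrix}\right)$ in the coordinates $j,j+1$. Then the meromorphic function $\GR(1+m+\mu_{j+1}-\mu_j)\,vW^\tau(g,\mu)$ is symmetric in $\mu_j$ and $\mu_{j+1}$.

\item Every irreducible generic representation of $G_n$ is some $\sigma(\kappa,\nu)$. Up to isomorphism it does not depend on the order of the blocks. Its Whittaker model is unique and is given by the Jacquet integral. If it is unitary, then $|\Re\nu_j|<\frac12$, and the pairs $(\kappa_j,-\bar\nu_j)$ are a permutation of the pairs $(\kappa_j,\nu_j)$. For imaginary $\nu$, $\sigma(\kappa,\nu)$ is irreducible and generic.

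\item The archimedean component $\sigma$ of $\phi\in\mathcal S_n$ is unitary and generic. The series $\F_\phi$ converges on the entries of every $W^\tau$, and it embeds the Whittaker model of $\sigma$ in $L^2_{\mathrm{cusp}}(\X)$. This space is the orthogonal sum over $\phi$ of the closures of the images. Finally,
\[ \zeta(ns)\sum_m|\lambda_\phi(m)|^2|\tilde m|^{-s}=\zeta(s)L(s,\Ad\phi),\qquad 0<L(1,\Ad\phi)<\infty. \]
\end{enumerate}
\end{thm}

For part 1, see \cite{J67,J09} and \cite[chapter 15]{Wa}; the functional equation is that of the classical Whittaker function, as recalled in \cite[section 2]{Bu}. For part 2, see \cite{Sh,V78,V86,Wa}, and for part 3, see \cite{Sh,Co,Go}.

\subsection{The minimal-weight Whittaker functions}

Let $l_c=\#\{j:\kappa_j\ge c\}$ be the column lengths of the partition $\kappa$, and set
\[ E_\kappa=\bigotimes_{c=1}^{\kappa_1}\textstyle\bigwedge^{l_c}\C^n,\qquad \displaystyle v_\kappa=\sum_{\pm}\bigotimes_{c=1}^{\kappa_1}(z_1\wedge\dots\wedge z_{l_c}). \]
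The sum is over one choice of sign in $z_j$ for each block with $n_j=2$. For a matrix $X$, not necessarily square, $\tau_\kappa(X)$ denotes $\bigotimes_c\bigwedge^{l_c}X$. Under $K_n$, the vector $v_\kappa$ generates the irreducible representation attached to the partition $\kappa$, and this is the minimal $K$-type of $\sigma$ \cite{V86}; see also lemma \ref{lem:one}.

For $I=\{i_1<\dots<i_l\}$, let $e_I=e_{i_1}\wedge\dots\wedge e_{i_l}$ and $\ell(I)=\sum(i_k-k)$. An orthonormal basis of $E_\kappa$ is given by $e_\bI=\bigotimes e_{I_c}$, where $\bI=(I_c)$ runs over the tuples of subsets of $\{1,\dots,n\}$ with $\#I_c=l_c$. Put $\ell(\bI)=\sum\ell(I_c)$. Empty sets, and factors $\bigwedge^0\C^n=\C$, may be appended freely.

Deleting the block $\sigma_1$ from $\sigma$ leaves a representation $\sigma^-=\sigma(\kappa^-,\nu^-)$ of $G_q$, where $q=n-n_1$. Let $a\in A_n$ and $b\in A_q$. We define a kernel $\K(a,b)$, and for $I\subset\{1,\dots,n\}$ and $J\subset\{1,\dots,q\}$ with $\#I=\#J+1$, a function $M_{I,J}(a,b)$ that is either zero or a monomial.

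\emph{If $n_1=1$}, let $C$ be the $(n-1)\times n$ bidiagonal matrix with $C_{jj}=a_j/b_j$ and $C_{j,j+1}=b_j/a_{j+1}$. Then
\[ \K=\varphi_0(C),\qquad M_{I,J}=\det C_{J^c,I^c}, \]
the minor on the rows outside $J$ and the columns outside $I$.

\emph{If $n_1=2$}, let $\theta_j=\arctan(b_{j-1}/a_j)$ for $1<j<n$, and $\theta_1=0$, $\theta_n=\frac\pi2$. Then
\[ \K=\prod_{j=1}^{n-1}\eta_j^{\frac{\kappa_1-1}2}e^{-2\pi\eta_j},\qquad \eta_j=\frac{y_j}{\cos\theta_j\sin\theta_{j+1}}. \]
Put $h_j=\#\{t\in I:t\le j\}-\#\{t\in J:t<j\}$. We set $M_{I,J}=0$ unless every $h_j$ is $0$ or $1$, and in that case
\[ M_{I,J}=\prod_{\substack{1<j<n\\ h_{j-1}=h_j}}\begin{cases}\cos\theta_j&\text{if }j\in I,\ h_j=1\text{ or }j\notin I,\ h_j=0,\\ \sin\theta_j&\text{otherwise.}\end{cases} \]

Write $M_{\bI,\bJ}=\prod_{c=1}^{\kappa_1}M_{I_c,J_c}$. Starting from the constant $1$ at $n=0$, define
\begin{equation}\label{eq:rec}
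\W_\bI(a,\sigma)=\sum_\bJ\int_{A_q}M_{\bI,\bJ}(a,b)\,\K(a,b)\,\W_\bJ(b,\sigma^-)\ab^{\nu_1}\dx b.
\end{equation}
The completed Whittaker function is
\[ W^*(uak,\sigma)=\psi(u)a^\rho\,\W^*(a,\sigma)\tau_\kappa(k),\qquad \W^*(a,\sigma)=\sum_\bI(-i)^{\ell(\bI)}\W_\bI(a,\sigma)e_\bI. \]
Lastly, put
\[ \Lambda(\sigma)=\prod_{n_j=2}\tfrac12\GC(\kappa_j)\prod_{j<k}(-i)^{\kappa_jn_k+\kappa_k}L(1,\sigma_j\times\tilde\sigma_k). \]

\begin{thm}\label{thm:Whitt}
For every $n$ and every weight $\kappa$, the integrals \eqref{eq:rec} converge absolutely to entire functions of $\nu$, and
\[ v_\kappa W^{\tau_\kappa}(g,\mu(\nu))=\Lambda(\sigma)^{-1}\,W^*(g,\sigma). \]
\end{thm}

Let $\widehat\W_\bI(s,\sigma)=\int\W_\bI(a,\sigma)\prod_{j<n}y_j^{s_j}\dx y_j$, taken over $a_n=1$.

\begin{cor}\label{cor:MB}
Put $w_0=0$ and $w_q=-\sum_{j>1}n_j\nu_j$. Then
\[ \widehat\W_\bI(s,\sigma)=\sum_{\bJ:\,M_{\bI,\bJ}\ne0}\int G_{\bI,\bJ}(s,w)\,\widehat\W_\bJ(w,\sigma^-)\prod_{k=1}^{q-1}\frac{dw_k}{4\pi i}, \]
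along vertical lines with all $\Re w_k$ large, for all $\Re s_j$ sufficiently large in terms of these lines. If $n_1=1$ and $M_{\bI,\bJ}=\prod C_{kk}^{\alpha_k}C_{k,k+1}^{\beta_k}$, then
\[ G_{\bI,\bJ}=\prod_{k=1}^{n-1}\GR(s_k-w_{k-1}+\nu_1+\alpha_k)\,\GR(s_k-w_k+\beta_k). \]
If $n_1=2$ and $M_{\bI,\bJ}=\prod\sin^{\alpha_k}\theta_k\cos^{\beta_k}\theta_k$, then, with $B$ the Euler beta function,
\begin{align*}
G_{\bI,\bJ}={}&\prod_{k=1}^{n-1}\GC\bigl(s_k-w_{k-1}+\nu_1+\tfrac{\kappa_1-1}2\bigr)\\
&\times\prod_{k=2}^{n-1}B\Bigl(\frac{s_{k-1}-w_{k-1}+\alpha_k}2,\frac{s_k-w_{k-2}+2\nu_1+\beta_k}2\Bigr).
\end{align*}
\end{cor}

For example, take $n=3$ and $\kappa=(d,0)$ with $d\ge2$. There is one $\bJ$ and no integral, and $\alpha_2$, $\beta_2$ count the occurrences of $\{1\}$ and $\{3\}$ in $\bI$. This gives the gamma quotients of \cite[theorem 5]{Bu}.

\subsection{Stade's formula}

Let $\sigma'=\sigma(\kappa',\nu')$ be a representation of $G_{n'}$, where $n'=n-1$ or $n$. We say the weights \emph{interlace} if, after padding with zeros,
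\[ \kappa_1\ge\kappa_1'\ge\kappa_2\ge\kappa_2'\ge\cdots. \]
Equivalently, $l_c-l_c'\in\{0,1\}$ for all $c$. Call the column $c$ \emph{short} if $l'_c<l_c$; there are $\Delta=\sum\kappa_j-\sum\kappa_j'$ short columns. If $\bI$ is an index for $\sigma'$, let $\bI^+$ be the index for $\sigma$ obtained by adjoining $n$ to $I_c$ in each short column. We set $\W_{\bI^+}=0$ if one of these $I_c$ already contains $n$. Define
\[ Z(s,\sigma,\sigma')=\sum_\bI\int_{A_{n'}}\W_\bI(a,\sigma')\,|a|^s\times\begin{cases}\W_{\bI^+}((a,1),\sigma)\,\dx a&\text{if }n'=n-1,\\ \W_{\bI^+}(a,\sigma)\,a_n^\Delta e^{-\pi a_n^2}\,\dx a&\text{if }n'=n.\end{cases} \]
These are the Rankin--Selberg integrals on the two minimal $K$-types, written in Iwasawa coordinates.

\begin{thm}\label{thm:Stade}
If the weights interlace, then for all $\nu,\nu'$ and for $\Re s$ large,
\[ Z(s,\sigma,\sigma')=L(s,\sigma\times\sigma'). \]
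\end{thm}

For $n'=n-1$ the hypothesis cannot be weakened. Without it, the branching law from $O(n)$ to $O(n-1)$ makes the Rankin--Selberg integral vanish on the minimal $K$-types.

\subsection{The minimal-weight forms and the full spectral expansion}

Let $\phi\in\mathcal S_n$ have archimedean component $\sigma=\sigma(\kappa,\nu)$, and let $\mu=\mu(\nu)$.

\begin{thm}\label{thm:Min}
Up to scalars, $\Phi^*=\F_\phi W^*(\cdot,\sigma)$ is the only $E_\kappa$-valued form with entries in $\phi$ that satisfies $\Phi^*(gk)=\Phi^*(g)\tau_\kappa(k)$. Its entries span the minimal $K$-type, and
\[ \int_\X\Phi^*(g)\Phi^*(g)^\dagger dg=\frac n2\,L(1,\sigma\times\tilde\sigma)\,L(1,\Ad\phi). \]
\end{thm}

For each irreducible representation $\tau$ of $K_n$, whether or not it occurs in $\sigma$, put
\[ \Phi^\tau=\F_\phi\bigl(\Sigma^\tau W^\tau(\cdot,\mu)\bigr),\qquad \widetilde\Phi^\tau=\F_\phi\bigl(\Sigma^\tau W^\tau(\cdot,-\bar\mu)\bigr). \]

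\begin{thm}\label{thm:Spec}
The entries of $\widetilde\Phi^\tau$ are cusp forms. For $F\in L^2_{\mathrm{cusp}}(\X)$ we have, with convergence in $L^2$,
\[ F(g)=\frac2n\sum_{\phi\in\mathcal S_n}\frac1{L(1,\Ad\phi)}\sum_\tau(\dim\tau)\Tr\Bigl(\Phi^\tau(g)\int_\X F(g')\widetilde\Phi^\tau(g')^\dagger dg'\Bigr). \]
\end{thm}

\section{Background}

\subsection{The minimal $K$-type}

\begin{lem}\label{lem:one}
We have $\mathcal V^{\tau_\kappa}=\C v_\kappa$. Hence, up to scalars, there is exactly one $E_\kappa$-valued function with entries in $\sigma$ that transforms on the right by $\tau_\kappa$.
\end{lem}
\begin{proof}
Expand $v\in\mathcal V^{\tau_\kappa}$ in the basis of $E_\kappa$ built from the vectors $z_j$. A basis tensor that occurs has at least $\kappa_j$ factors from block $j$, because of its $SO(2)$-weight or its parity. There are $\sum\kappa_j$ factors in all, so it has exactly $\kappa_j$ from block $j$, and they carry the same sign. A vector cannot repeat within a wedge product. So $z_1$ occurs in all $\kappa_1$ columns, then $z_2$ occurs in all $\kappa_2$ columns that are not yet full, and so on. The tensor is thus a summand of $v_\kappa$. Invariance under the reflections in $e_{p_j}$, for $n_j=2$, makes the coefficients equal. Conversely, $v_\kappa$ has the required weights and signs.
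\end{proof}

\subsection{Godement sections}

Let $p=m$ or $m+1$, and let $\Phi$ be a matrix-valued polynomial times $\varphi_0$ on the $m\times p$ matrices. For $s\in\C^m$, $b\in A_m$ and $a\in A_p$, put
\begin{align*}
\cZ_s(\Phi)&=\int\Phi(X)\prod_jX_{jj}^{s_j}\,\dx X_{jj}\prod_{j>k}dX_{jk},\\
\D_{b,a}(\Phi)&=\int\Phi(X)\,e\Bigl(-\sum_{j<p}X_{j,j+1}\frac{b_j}{a_{j+1}}\Bigr)\prod_{j<k}dX_{jk}.
\end{align*}
In the first integral $X$ is lower triangular with positive diagonal. In the second, $X$ is upper triangular with $X_{jj}=a_j/b_j$. Thus $\D_{b,a}(\Phi)$ is a polynomial times a Gaussian in the variables $a_j/b_j$ and $b_j/a_{j+1}$.

The next lemma is a matrix form of identities in \cite{J09,IM}. We include the proof to fix the constants. A scalar added to a vector is added to each coordinate.

\begin{lem}\label{lem:God}
Suppose $\Phi(k'Xk)=\tau'(k')\Phi(X)\tau(k)$ for $k'\in SO(m)$ and $k\in SO(p)$. Let $\mu\in\C^m$, and let $\Re\alpha$ be large. If $p=m+1$, then
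\begin{equation}\label{eq:G1}
\int_{A_m}\W^{\tau'}(b,\mu)\D_{b,a}(\Phi)\ab^\alpha\dx b=\cZ_{1+\alpha-\mu}(\Phi)\,\W^\tau(a,(\mu,\alpha)),
\end{equation}
and the left side is entire in $(\mu,\alpha)$. If $p=m$, then
\begin{equation}\label{eq:G2}
\int_{A_m}\D_{b,a}(\Phi)\cW^\tau(a,\mu)\ab^\alpha\dx a=\cW^{\tau'}(b,\mu)\,\cZ_{\alpha+\mu}(\Phi).
\end{equation}
\end{lem}
\begin{proof}
The left sides converge locally uniformly by theorem \ref{thm:ext}(1), so we may assume $\Re\mu_1<\dots<\Re\mu_m$. We integrate over $\det h>0$, giving $SO(m)$ mass one. For $h=\bar ubk$ we have $dh=b^{2\rho}d\bar u\,\dx b\,dk$.

For \eqref{eq:G1}, let
\[ F(g)=|g|^{\alpha+\frac m2}\int f^{\tau'}(h,\mu)\,\Phi\bigl(h^{-1}(1_m,0)g\bigr)|h|^{-\alpha-\frac p2}dh. \]
The integrand is right $SO(m)$-invariant. A change of variables shows that $F$ transforms like $f^\tau(\cdot,(\mu,\alpha))$ under $\bar U_pA_p$ and $SO(p)$, so $F=F(1)f^\tau$. Taking $h=\bar ubk$ and $X=(b^{-1}\bar u^{-1},0)$ gives $F(1)=\cZ_{1+\alpha-\mu}(\Phi)$.

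Now integrate $F(ua)\overline{\psi(u)}$ over $U_p$. Write $h=u'bk$ and replace $u$ by $\diag(u',1)u$. The integral over $u'$ is $W^{\tau'}(b,\mu)$. In the integral over $u$, put $X=b^{-1}(1_m,0)ua$, so that $du=\prod b_j^{p-j}\prod a_k^{1-k}dX$. Collecting the powers of $a$ and $b$ gives \eqref{eq:G1}. With absolute values inserted, the same steps lead to $\int\prod e^{-ca_j^2/b_j^2}b_j^{\Re(\mu_j-\alpha)}\dx b<\infty$ for some $c>0$, which justifies them.

For \eqref{eq:G2}, let $\check f^\tau=f^\tau(\cdot,\bar\mu)^\dagger$ and $F(g)=\int\Phi(h)\check f^\tau(gh)|h|^{\alpha+\frac{m-1}2}dh$. As before, $F=\check f^{\tau'}F(1)$ and $F(1)=\cZ_{\alpha+\mu}(\Phi)$. Integrate $F(ub)\psi(u)$ over $U_m$ under the integral sign, write $bh=u'ak$, and put $X=b^{-1}u'a$.
\end{proof}

\subsection{Pluriharmonic polynomials}

Fix $d\ge2$. A polynomial $P$ on the $m\times2m$ matrices $x$, with rows $x_1,\dots,x_m$, has \emph{weight $d$} if $P(hx)=(\det h)^dP(x)$. It is \emph{pluriharmonic} if it is killed by all the operators $\nabla_{x_j}\cdot\nabla_{x_k}$.

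Let $T$ be a tempered distribution on $\R^2$ that is homogeneous of degree $d-2$; that is, $T(\varphi(c\,\cdot))=c^{-d}T(\varphi)$ for $c>0$. Put
\[ T^\pm=T\bigl(2^{-d}(\xi\mp i\xi')^d\varphi_0(\xi,\xi')\bigr). \]

\begin{lem}\label{lem:harm}
Let $P$ be pluriharmonic of weight $d$, and let $T_1,\dots,T_m$ be such distributions. Let $\R^{2m}$ be the orthogonal sum of planes $V_j$ with orthonormal bases $u_j,u_j'$. In $P(x)\varphi_0(x)$, put $x_j=\xi_ju_j+\xi_j'u_j'+x_j''$, apply $T_j$ in $(\xi_j,\xi_j')$, and integrate $x''_j$ over $\bigoplus_{k>j}V_k$. The result is
\[ \sum_{\epsilon\in\{\pm\}^m}\Bigl(\prod_jT_j^{\epsilon_j}\Bigr)P(u_1+i\epsilon_1u_1',\dots,u_m+i\epsilon_mu_m'). \]
The same holds with $k<j$ in place of $k>j$.
\end{lem}
\begin{proof}
Fix $x_2,\dots,x_m$. As a function of $x_1$, $P$ is harmonic and homogeneous of degree $d$. Let $\varphi(\xi,\xi')$ be the integral of $P\varphi_0(x_1)$ over $x_1''$. It is a Gaussian times a polynomial of parity $(-1)^d$ and degree at most $d$, whose part of degree $d$ is $P(\xi u_1+\xi'u_1')$. Its angular frequencies $k$ therefore satisfy $|k|\le d$ and $k\equiv d\pmod2$, and the two components with $|k|=d$ are
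\[ P(u_1\pm iu_1')\,2^{-d}(\xi\mp i\xi')^d\varphi_0(\xi,\xi'). \]

Each angular component of $T_1$ is a multiple of $r^{d-2}e^{ik\theta}$, since no non-zero distribution of degree $d-2$ is supported at the origin. For $|k|\le d-2$ and $k\equiv d\pmod 2$, this function is a polynomial of degree $d-2$. It pairs to zero with $\varphi$, because a homogeneous harmonic polynomial is orthogonal, for the Gaussian measure, to all polynomials of lower degree. Hence
\[ T_1(\varphi)=\sum_\pm T_1^\pm P(u_1\pm iu_1',x_2,\dots,x_m). \]

Let $z=u_1\pm iu_1'$, and write the $V_1$-component of $x_j$ as $s_jz+t_j\bar z$. The $V_1$-part of $\nabla_{x_j}\cdot\nabla_{x_k}$ is $\frac12(\partial_{s_j}\partial_{t_k}+\partial_{t_j}\partial_{s_k})$. By row operations, $P(z,x_2,\dots,x_m)$ does not depend on the $s_j$. Its restriction to $x_2,\dots,x_m\in V_1^\perp$ is therefore pluriharmonic of weight $d$, and we conclude by induction. The last statement follows by reversing the order of the rows.
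\end{proof}

We need three distributions. For $\eta>0$ and $\Re s$ large, let
\begin{align*}
T_\eta(\varphi)&=\int_0^\infty\!\!\int_\R\varphi(\xi,\xi')\,e(-\eta\xi'/\xi)\,\xi^{d-1}d\xi'\,\dx\xi,\\
S_s(\varphi)&=\int_0^\infty T_\eta(\varphi)\,\eta^s\dx\eta,\qquad S(\varphi)=\int_0^\infty\varphi(\xi,0)\,\xi^d\dx\xi.
\end{align*}
Substituting $\xi'=\xi x$ gives $T_\eta^\pm=\frac12\GC(d)\int_\R(1\pm ix)^{-d}e(-\eta x)dx$. By the residue theorem,
\begin{equation}\label{eq:Tpm}
\begin{gathered}
T_\eta^+=S_s^+=0,\qquad T_\eta^-=\eta^{d-1}e^{-2\pi\eta},\\ S_s^-=\GC(s+d-1),\qquad S^\pm=\tfrac12\GC(d).
\end{gathered}
\end{equation}

\section{Going Up}

\subsection{The kernel for a discrete series block}

Let $m=n-1$ and $d\ge2$, and let $\theta_j$, $\eta_j$ and $\K$ be as in the case $n_1=2$, $\kappa_1=d$. Give $\R^{2m}$ the orthonormal basis $e_1,\dots,e_n,e_1',\dots,e_{n-2}'$. We split it as $\R^p\oplus\R^q$ in two ways:
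\begin{enumerate}
\item[(A)] $(p,q)=(m+1,m-1)$, separating the $e_j$ from the $e_j'$;
\item[(B)] $(p,q)=(m,m)$, doing the same after renaming $e_n$ as $e_m'$.
\end{enumerate}
Accordingly we write $x=(X,X')$. For $a\in A_n$ and $b\in A_{n-2}$, the vectors
\[ u_j=\cos\theta_j\,e_j-\sin\theta_j\,e_{j-1}',\qquad u_j'=\sin\theta_{j+1}\,e_{j+1}+\cos\theta_{j+1}\,e_j'\qquad(1\le j\le m) \]
form an orthonormal basis, with $u_1=e_1$ and $u_m'=e_n$. Let $x(a,b)$ have the rows $u_j-iu_j'$. Let $x^\pm$ have the rows $e_j-ie_j'$ for $j<m$ and the last row $e_m\pm ie_n$. All of these matrices satisfy $xx^T=0$.

\begin{prop}\label{prop:two}
Let $P$ be a matrix-valued polynomial of weight $d$ with $P(Xk,X'k')=\tau'(k')^{-1}P(X,X')\tau(k)$ for $k\in SO(p)$ and $k'\in SO(q)$. Let $\mu\in\C^q$, let $\Re\alpha$ be large, and put $\alpha_\pm=\alpha\pm\frac{d-1}2$. In case \textup{(A)},
\begin{multline}\label{eq:A}
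\int_{A_{n-2}}\W^{\tau'}(b,\mu)P(x(a,b))\K(a,b)\ab^\alpha\dx b\\
=\tfrac12\GC(d)\prod_j\GC(1+\alpha_+-\mu_j)\sum_\pm P(x^\pm)\,\W^\tau(a,(\mu,\alpha_-,\alpha_+)).
\end{multline}
In case \textup{(B)},
\begin{multline}\label{eq:B}
\int_{A_{n-1}}P(x((a,1),b))\K((a,1),b)\cW^\tau(a,\mu)\ab^\alpha\dx a\\
=\prod_j\GC(\alpha_++\mu_j)\,\cW^{\tau'}((b,1),\mu)P(x^-).
\end{multline}
\end{prop}

\begin{proof}
For the Fischer inner product, the pluriharmonic polynomials are the orthogonal complement of the ideal generated by the entries of $xx^T$. Both summands are stable under $G_m\times O(2m)$. Projecting $P$ to the first summand changes neither its equivariance nor its values on $xx^T=0$. So we may assume $P$ is pluriharmonic.

For $q\times m$ matrices $Y$, put
\[ \Psi(X,Y)=\int(P\varphi_0)(X,X')\,e(-\Tr YX')\,dX'. \]
Then $\Psi(Xk,k'Y)=\tau'(k')\Psi(X,Y)\tau(k)$, and $\Psi(k_0X,Y)=\Psi(X,Yk_0)$ for $k_0\in SO(m)$. Consider the column-valued functions $\varphi(Y)$ with $\varphi(k'Y)=\tau'(k')\varphi(Y)$ that are $\varphi_0$ times a polynomial of degree at most $md$. Let the columns of $\Phi_2$ be an orthonormal basis of this space. Then $\Phi_2(Yk_0)=\Phi_2(Y)\tau_0(k_0)$ for a unitary representation $\tau_0$ of $SO(m)$. We can write $\Psi(X,Y)=\Phi_2(Y)\Phi_1(X)$ in a unique way, and uniqueness gives $\Phi_1(k_0Xk)=\tau_0(k_0)\Phi_1(X)\tau(k)$.

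In case (A), apply \eqref{eq:G1} to $(\Phi_2,\alpha_-)$ and then to $(\Phi_1,\alpha_+)$. This gives
\[ \int\W^{\tau'}(b,\mu)\,H\ab^\alpha\dx b=N\,\W^\tau(a,(\mu,\alpha_-,\alpha_+)), \]
where
\begin{align*}
H&=(|a||b|)^{\frac{d-1}2}\int_{A_m}\D_{b,t}(\Phi_2)\D_{t,a}(\Phi_1)|t|^{1-d}\dx t,\\
N&=\cZ_{1+\alpha_--\mu}(\Phi_2)\,\cZ_{(1+\alpha_+-\mu,\,d)}(\Phi_1).
\end{align*}
Both are linear functionals of $\Psi$. We rewrite them in terms of $P\varphi_0$ by Fourier inversion.

In $\D_{b,t}$, the $j$-th column of $Y$ has $Y_{kj}=0$ for $k>j$ and $Y_{jj}=t_j/b_j$. The entry $Y_{j-1,j}$ is integrated against $e(-Y_{j-1,j}b_{j-1}/t_j)$, and the entries above it against $1$. Dually, $X'_{jk}$ is integrated against $1$ for $k>j$, and $X'_{jj}$ against $e(-X'_{jj}t_j/b_j)$, while $X'_{j,j-1}=-b_{j-1}/t_j$ and the earlier entries vanish. Combining this with $\D_{t,a}$, the $j$-th row of $x$ is
\[ \xi_ju_j+\xi_j'u_j'+x_j'',\qquad \xi_j=\frac{a_j}{t_j\cos\theta_j}. \]
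Here $x''_j$ is integrated over the span of the $u_k,u_k'$ with $k>j$, and $\xi_j'$ is integrated against
\[ e\Bigl(-\frac{t_j\xi_j'}{a_{j+1}\sin\theta_{j+1}}\Bigr)=e(-\eta_j\xi_j'/\xi_j). \]
The integrals over $t_j$ and $\xi'_j$ thus form the distribution $(a_j/\cos\theta_j)^{1-d}T_{\eta_j}$. Since $|a||b|\prod\eta_j=\prod_{j\le m}(a_j/\cos\theta_j)^2$, lemma \ref{lem:harm} and \eqref{eq:Tpm} give
\[ H=P(x(a,b))\,\K(a,b). \]

For $N$, take $V_j=\langle e_j,e_j'\rangle$ for $j\le q$ and $V_m=\langle e_m,e_n\rangle$. By the same inversion, the $j$-th row of $x$ is integrated over the $V_k$ with $k<j$ and vanishes on those with $k>j$. For $j\le q$, the distribution on $V_j$ is $S_{1+\alpha_--\mu_j}$, as one sees by putting $\eta=X_{jj}Y_{jj}$. On $V_m$ it is $S$. Lemma \ref{lem:harm} and \eqref{eq:Tpm} now give \eqref{eq:A}.

In case (B), apply \eqref{eq:G2} to $(\Phi_1,\alpha_+)$ and then to $(\Phi_2,\alpha_-)$ at the point $(b,1)$. The functional $\D_{(b,1),t}(\Phi_2)\D_{t,a}(\Phi_1)$ treats the coordinate $e_m'$ exactly as the functional above treats $e_n$ when $a_n=1$. So the kernel is $H$ at $((a,1),b)$. The constant is $\cZ_{\alpha_-+\mu}(\Phi_2)\cZ_{\alpha_++\mu}(\Phi_1)$. It is computed like $N$, with $S_{\alpha_-+\mu_j}$ on all $m$ planes $\langle e_j,e_j'\rangle$, and this gives \eqref{eq:B}.
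\end{proof}

\subsection{The minors}

For either splitting, define a matrix $R(x)$ of maximal minors as follows. For $J\subset\{1,\dots,q\}$ and $I\subset\{1,\dots,p\}$, the entry $R(x)_{J,I}$ is the coefficient of $e'_1\wedge\dots\wedge e'_q\wedge e_I$ in $x_1\wedge\dots\wedge x_m\wedge e_J'$. Then $R(x)$ maps $\bigwedge^l\C^q$ to $\bigwedge^{l+m-q}\C^p$. It has weight one and is equivariant for $SO(p)\times SO(q)$. A tensor product of $d$ of its graded pieces therefore satisfies the hypotheses of proposition \ref{prop:two}.

\begin{lem}\label{lem:min}
In case \textup{(A)},
\begin{gather*}
R(x(a,b))_{J,I}=(-i)^{\ell(I)-\ell(J)}M_{I,J}(a,b),\\
e_JR(x^\pm)=(-i)^{n-2+\#J}(e_m\pm ie_n)\wedge e_J.
\end{gather*}
In case \textup{(B)}, $R(x^-)$ is the scalar $(-i)^{m+l}$ on $\bigwedge^l\C^m$. Moreover, for $\#I=\#J^+=l$,
\[ R(x(a,b))_{J^+,I}=(-i)^{m+l}(-i)^{\ell(I)-\ell(J^+)}M_{I^+,J}(a,b), \]
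where $(I^+,J)=(I,J^+\setminus\{m\})$ if $m\in J^+$, and $(I^+,J)=(I\cup\{n\},J^+)$ otherwise.
\end{lem}

\begin{proof}
Expand $\bigwedge_j(u_j-iu_j')$, writing $h_j=1$ when $u_j$ is chosen and $h_j=0$ when $-iu_j'$ is chosen. For $1<j<n$, the plane $\langle e'_{j-1},e_j\rangle$ contributes
\[ e_{j-1}'\wedge e_j,\qquad \cos\theta_j\,e_j-\sin\theta_j\,e'_{j-1},\qquad \sin\theta_j\,e_j+\cos\theta_j\,e'_{j-1},\qquad 1 \]
for $(h_{j-1},h_j)=(0,1),(1,1),(0,0),(1,0)$, respectively. Also $e_1$ occurs exactly when $h_1=1$, and $e_n$ exactly when $h_m=0$. So the term $e'_{J^c}\wedge e_I$ can arise only from the sequence $h$ in the definition of $M_{I,J}$, and its coefficient has absolute value $M_{I,J}$.

The number of factors $-i$ is $m-\sum_{j\le m}h_j=\ell(I)-\ell(J)$. Each $e_k'$ with $k\notin J$ carries the sign $(-1)^{h_k}$ and is preceded by $\#\{t\in I:t\le k\}$ of the vectors $e_t$. Moving it past them leaves the sign $(-1)^{\#\{t\in J:t<k\}}$. The product of these signs is the sign of $e'_{J^c}\wedge e'_J$ relative to $e_1'\wedge\dots\wedge e'_{n-2}$. Since $\#I\cdot\#J$ is even, the first formula follows.

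The last formula follows from the first. In both subcases, moving $e_n=e_m'$ past $e_I$ gives the sign $(-1)^l$, and $\ell(I^+)-\ell(J)=\ell(I)-\ell(J^+)+m-l$.

Finally, in a wedge product containing $e_j-ie_j'$, any further factor $e_j'$ may be replaced by $-ie_j$. This gives the values at $x^\pm$.
\end{proof}

\subsection{The minimal-weight Whittaker functions}\label{sect:proof}

\begin{proof}[Proof of theorem \ref{thm:Whitt}]
We begin with convergence. The kernel $\K$ decays exponentially in each of the variables
\begin{equation}\label{eq:vars}
a_j/b_j\ \text{ and }\ b_j/a_{j+n_1}\quad(j\le q),\qquad\text{and also } y_{n-1}\text{ if }n_1=2.
\end{equation}
For $n_1=2$ this follows from $\eta_j^2=(a_j^2+b_{j-1}^2)(a_{j+1}^{-2}+b_j^{-2})$, where $b_0=0$ and $b_{n-1}=\infty$. By induction, $\W_\bI$ is entire in $\nu$ and has polynomial growth in $a$, locally uniformly in $\nu$. It therefore suffices to prove the identity for generic $\nu$ with $\Re\nu_1$ large, assuming it for $\sigma^-$. Note that \eqref{eq:rec} applies the matrix $(-i)^{\ell(\bI)-\ell(\bJ)}M_{\bI,\bJ}\K$ to the row $\W^*(b,\sigma^-)$.

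Suppose $\kappa_1\ge2$. Use \eqref{eq:A} with $d=\kappa_1$, $\alpha=\nu_1$ and $P=\bigotimes_cR:E_{\kappa^-}\to E_\kappa$, and multiply on the left by $\Lambda(\sigma^-)v_{\kappa^-}$. By lemma \ref{lem:min}, the left side is $\W^*(a,\sigma)$, and
\[ \sum_\pm v_{\kappa^-}P(x^\pm)=(-i)^{\kappa_1(n-2)+\kappa_2+\dots+\kappa_r}v_\kappa. \]
The product over $j$ in \eqref{eq:A} is $L(1,\sigma_1\times\tilde\sigma^-)$, because $\kappa_1$ is the largest weight. The right side is thus $\Lambda(\sigma)v_\kappa\W^{\tau_\kappa}(a,\mu(\nu))$.

Suppose $\kappa_1=1$, and write $l=l_1$. Use \eqref{eq:G1} with $\alpha=\nu_1$ and
\[ \Phi(X)_{J,I}=i^{n-l}(-1)^{\ell(I)+\ell(J)}\det X_{J^c,I^c}\,\varphi_0(X). \]
This is equivariant by Jacobi's identity for complementary minors. A minor has degree at most one in each entry. So $\D_{b,a}$ replaces $X_{j,j+1}$ by $-iC_{j,j+1}$, the higher entries by zero, and the Gaussian by $\K$. The number of factors $-i$ is $n-l-\ell(I)+\ell(J)$, and hence
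\[ \D_{b,a}(\Phi)_{J,I}=(-i)^{\ell(I)-\ell(J)}M_{I,J}\K. \]
Next, $v_{\kappa^-}=\pm e_J$ with $J^c=\{1,\dots,n-l\}$. For lower triangular $X$, the only non-zero minor on these rows is $X_{11}\cdots X_{n-l,n-l}$. Therefore
\[ v_{\kappa^-}\cZ_{1+\nu_1-\mu(\nu^-)}(\Phi)=(-i)^{n-l}L(1,\sigma_1\times\tilde\sigma^-)\,v_{\kappa^-}\wedge e_n. \]
Since $v_{\kappa^-}\wedge e_n=(-1)^{l-1}v_\kappa$, the phase is $(-i)^{(n-1)+(l-1)}$, as required.

For $\kappa_1=0$, use \eqref{eq:G1} with $\Phi=\varphi_0$.
\end{proof}

By Cauchy's formula in $\nu$, the bounds of theorem \ref{thm:ext}(1) now hold for $W^*$, including at the poles of $\Lambda$.

\begin{proof}[Proof of corollary \ref{cor:MB}]
These bounds allow Mellin inversion, which gives
\[ \W_\bJ(b,\sigma^-)=\int\widehat\W_\bJ(w,\sigma^-)\prod_{j=1}^qb_j^{w_{j-1}-w_j}\prod_{k=1}^{q-1}\frac{dw_k}{4\pi i}. \]
Insert this in \eqref{eq:rec} and take the Mellin transform. If $n_1=1$, use the non-zero entries of $C$ as coordinates; each contributes one factor $\GR$.

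If $n_1=2$, use the coordinates $y_k$ and $\theta_k$. The integral over $y_k$ is $\GC(t_k+\frac{\kappa_1-1}2)(\cos\theta_k\sin\theta_{k+1})^{t_k}$, where $t_k=s_k-w_{k-1}+\nu_1$. What remains in $\theta_k$ is
\[ \int_0^{\pi/2}(\sin\theta)^{t_{k-1}+\alpha_k}(\cos\theta)^{t_k+\beta_k}(\tan\theta)^{w_{k-2}-w_{k-1}-\nu_1}\frac{2\,d\theta}{\sin\theta\cos\theta}, \]
and this is the stated beta function.
\end{proof}

\section{Going Down}\label{sect:Down}

We now prove theorem \ref{thm:Stade}. By analytic continuation, we may assume $\nu'$ is generic. Let $\Xi(a)$ be the column vector with entries $i^{\ell(\bI)}\W_\bI(a,\sigma')$. By theorem \ref{thm:Whitt}, it is a constant multiple of $\cW^{\tau_{\kappa'}}(a,\mu')v_{\kappa'}^\dagger$, where $\mu'=\mu(\nu')$.

\subsection{Removing the largest block}

Suppose that $n'=n-1$ or $\kappa_1\le1$. We show that
\begin{equation}\label{eq:down}
Z(s,\sigma,\sigma')=L(s,\sigma_1\times\sigma')\,Z(s,\sigma',\sigma^-).
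\end{equation}
The pair $(\sigma',\sigma^-)$ again has interlacing weights and satisfies one of the two conditions. Both sides of theorem \ref{thm:Stade} equal $1$ when $n'=0$, so \eqref{eq:down} proves the theorem for these pairs.

Insert \eqref{eq:rec} in the definition of $Z$. The double integral converges absolutely for large $\Re s$, because $|a|$ is a product of positive powers of $a_n$ and of all the variables \eqref{eq:vars}. We integrate over $a$ first. Below, $\bJ^+$ is formed with respect to the pair $(\sigma',\sigma^-)$. A column $c\le\kappa_1$ is short for this pair exactly when it is not short for $(\sigma,\sigma')$.

Let $\kappa_1\ge2$, so that $n'=n-1$. Use \eqref{eq:B} with $d=\kappa_1$ and $\alpha=s+\nu_1$. For $P$, take the tensor product over $c\le\kappa_1$ of the pieces of $R$ on $\bigwedge^{l_c'}\C^{n-1}$; some $l_c'$ may be zero. The scalars $(-i)^{m+l_c'}$ of lemma \ref{lem:min} appear on both sides and cancel. Multiplying on the right by $v_{\kappa'}^\dagger$ and taking the entry at $\bJ^+$, we get
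\begin{multline*}
\sum_\bI\int(M_{\bI^+,\bJ}\K)((a,1),b)\,\W_\bI(a,\sigma')\ab^{s+\nu_1}\dx a\\=L(s,\sigma_1\times\sigma')\,\W_{\bJ^+}((b,1),\sigma').
\end{multline*}
This gives \eqref{eq:down}.

Let $\kappa_1=1$. Use \eqref{eq:G2} on $G_{n'}$ with $\Phi(X)_{J,I}=(-1)^{\ell(I)+\ell(J)}\det X_{J^c,I^c}\,\varphi_0(X)$, where $\#I=\#J=l_1'$. The matrix $\cZ_{s+\nu_1+\mu'}(\Phi)$ is diagonal, and it multiplies $v_{\kappa'}^\dagger$ by $L(s,\sigma_1\times\sigma')$. Let $C'$ be the square bidiagonal matrix with entries $a_j/b_j$ and $b_j/a_{j+1}$. Computing $\D_{b,a}$ as in section \ref{sect:proof}, we obtain
\begin{equation}\label{eq:ps}
\sum_I\int\det C'_{J^c,I^c}\,\varphi_0(C')\,\W_I(a,\sigma')\ab^{s+\nu_1}\dx a=L(s,\sigma_1\times\sigma')\W_J(b,\sigma').
\end{equation}

If $n'=n$, take $b_n=1$. Then $C'$ is $C$ with the row $(0,\dots,0,a_n)$ appended, and
\[ a_n^\Delta e^{-\pi a_n^2}M_{I^+,J}\K=\det C'_{(J^+)^c,I^c}\,\varphi_0(C'). \]
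If $n'=n-1$, then $a_n=1$, and $C$ is $C'$ with the column $(0,\dots,0,b_{n-1})^T$ appended. So
\[ M_{I^+,J}\K=b_{n-1}^{1-\Delta}e^{-\pi b_{n-1}^2}\det C'_{(J^+)^c,I^c}\,\varphi_0(C'). \]
In both identities, a term whose index $I^+$ or $J^+$ is undefined is read as zero. In each case \eqref{eq:ps} gives \eqref{eq:down}. For $\kappa_1=0$, the argument is the same with only the Gaussians present.

\subsection{An eigenvalue}

\begin{lem}\label{lem:GJ}
Let $\Phi=\tau_\kappa\varphi_0$ on the $n\times n$ matrices, let $\mu=\mu(\nu)$, and let $v$ be a summand of $v_\kappa$. For $\Re s$ large,
\[ v\,\cZ_{s-\mu}(\Phi)=L(s,\tilde\sigma)\,v,\qquad \cZ_{s+\mu}(\Phi)\,v^\dagger=L(s,\sigma)\,v^\dagger. \]
This remains true if the blocks are placed along the diagonal in any other order.
\end{lem}
\begin{proof}
The vector $v\tau_\kappa(X)$ is a linear image of $\bigotimes_j(z_jX)^{\otimes\kappa_j}$, and different blocks involve different rows of $X$. So we treat one block at a time. A block of size one contributes $\GR(s-\nu_j+\kappa_j)z_j^{\otimes\kappa_j}$.

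Take a block of size two and weight $d$. The coordinates of $z_jX$ to the left of the block are complex Gaussian variables on which the integrand depends holomorphically, so they may be set to zero. Inside the block, $X=\left(\begin{smallmatrix}x&0\\u&y\end{smallmatrix}\right)$ and $z_jX=(x\pm iu,\pm iy)$. Put $t=s-\nu_j+\frac{d-1}2$. We have $\int(x\pm iu)^k\varphi_0(x,u)\,du=(-\frac1{2\pi}\frac d{dx})^ke^{-\pi x^2}$. Integrating by parts, for $0\le k\le d$,
\begin{multline*}
\int(x\pm iu)^ky^{d-k}\varphi_0(x,u,y)\,x^ty^{t-d+1}du\,\dx x\,\dx y\\
=\frac{(t-1)\cdots(t-k)}{(2\pi)^k}\GR(t-k)\GR(t-k+1)=\GC(t).
\end{multline*}
This does not depend on $k$, so the block contributes $\GC(t)z_j^{\otimes d}$. The second formula is proved in the same way, using columns and exchanging the roles of $x$ and $y$.
\end{proof}

\subsection{Equal ranks}

Let $n'=n$. By analytic continuation, we may assume $\nu$ is imaginary. Let $\sigma^+=\sigma((\kappa,0),(\nu,0))$, a representation of $G_{n+1}$. We already know that
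\begin{equation}\label{eq:plus}
Z(s,\sigma^+,\sigma')=L(s,\sigma')L(s,\sigma\times\sigma').
\end{equation}
Taking $\sigma'=\sigma$ shows that $W^*(\cdot,\sigma)$ and $W^*(\cdot,\sigma^+)$ are non-zero. With $\Phi=\tau_\kappa\varphi_0$ on the $n\times(n+1)$ matrices, we claim that
\begin{equation}\label{eq:lift}
\int_{A_n}\W^*(b,\sigma)\D_{b,a}(\Phi)\,\dx b=\omega\,\W^*(a,\sigma^+),\qquad|\omega|=1.
\end{equation}
Up to the constant, this is the propagation formula of \cite{CC}.

To prove the claim, let $w_l$ be the antidiagonal permutation matrix, and put $F^\vee(g)=\overline{F(w_l(g^T)^{-1})}$. This is an antilinear involution. From the definition of the Jacquet integral,
\[ \bigl(v_\kappa W^{\tau_\kappa}(\cdot,\mu)\bigr)^\vee=v^\vee W^{\tau_\kappa}(\cdot,\mu^\vee),\qquad v^\vee=\bar v_\kappa\tau_\kappa(w_l),\quad\mu^\vee=-(\bar\mu_n,\dots,\bar\mu_1). \]
As $\nu$ is imaginary, $\mu^\vee$ is $\mu$ with its blocks in the opposite order, and $v^\vee$ is a linear combination of the summands of $v_\kappa$ for that order. By theorem \ref{thm:ext}(2), the entries of $W^*(\cdot,\sigma)^\vee$ lie in the Whittaker model of $\sigma$. By lemma \ref{lem:one}, $W^*(\cdot,\sigma)^\vee$ is a multiple of $W^*(\cdot,\sigma)$, and the multiple has modulus one because $\vee$ is an antilinear involution. The same holds for $\sigma^+$, whose reversed data are $v^\vee$ and $(\mu^\vee,0)$.

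Now use \eqref{eq:G1} and lemma \ref{lem:GJ}, continued to $\alpha=0$. They show that the transform in \eqref{eq:lift} takes $v^\vee\W^{\tau_\kappa}(\cdot,\mu^\vee)$ to $L(1,\tilde\sigma)v^\vee\W^{\tau_\kappa}(\cdot,(\mu^\vee,0))$. Since $|\Lambda(\sigma^+)/\Lambda(\sigma)|=|L(1,\sigma)|=|L(1,\tilde\sigma)|$, the claim follows.

For a column vector $x$, let $\Xi\wedge x$ be the result of wedging with $x$ in every short column. Put $N=\sum_{c\text{ short}}(n-l_c)$. Multiply \eqref{eq:lift} at $(a,1)$ by $(\Xi(a)\wedge e_{n+1})|a|^s$ and integrate over $A_n$. The right side becomes $(-i)^{N+\Delta}\omega Z(s,\sigma^+,\sigma')$.

On the left side, write the argument of $\Phi$ as $(X,x)$, with $x$ the last column. Then
\[ \tau_\kappa(X,x)(\Xi\wedge e_{n+1})=(\tau_{\kappa'}(X)\Xi)\wedge x. \]
The functional $\D_{b,(a,1)}$ acts as $\D_{b,a}$ in $X$, and as the Fourier transform at $b_ne_n$ in $x$.

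Every contraction of $v_\kappa$ between two different columns vanishes. Indeed, within a summand $z_j\cdot z_k=0$ unless $j=k$ and $n_j=1$, and such a $z_j$ can occur only in the first column. The same is true of $\W^*(b,\sigma)$, which lies in the $K_n$-span of $v_\kappa$. So for any $\Xi'$, the polynomial $x\mapsto\W^*(b,\sigma)(\Xi'\wedge x)$ is harmonic and homogeneous of degree $\Delta$. By Hecke's identity, its product with $\varphi_0$ is an eigenfunction of the Fourier transform with eigenvalue $(-i)^\Delta$.

By \eqref{eq:G2} and lemma \ref{lem:GJ}, the integral over $a$ is
\[ \int\D_{b,a}(\tau_{\kappa'}\varphi_0)\,\Xi(a)|a|^s\dx a=L(s,\sigma')\,\Xi(b)|b|^s. \]
The left side is therefore $(-i)^{N+\Delta}L(s,\sigma')Z(s,\sigma,\sigma')$. Comparing with \eqref{eq:plus},
\[ Z(s,\sigma,\sigma')=\omega\,L(s,\sigma\times\sigma'). \]
This extends to all $\nu'$, and $\omega$ does not depend on $\sigma'$. Take $\sigma'=\tilde\sigma$ and $s$ real. Then $\W_\bI(a,\sigma')=\overline{\W_\bI(a,\sigma)}$, so both $Z$ and $L$ are positive. Hence $\omega=1$, and theorem \ref{thm:Stade} is proved.

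\section{The structure of the cusp forms}

\subsection{The minimal-weight forms}

Fix $\phi\in\mathcal S_n$. The uniqueness in theorem \ref{thm:Min} follows from theorems \ref{thm:ext} and \ref{thm:Whitt} and lemma \ref{lem:one}.

For $W,W'$ in the Whittaker model of $\sigma$, the Rankin--Selberg unfolding \cite{Co,Go} and theorem \ref{thm:ext}(3) give
\begin{multline*}
\int_{\Gamma\backslash G_n}\F_\phi W(g)\overline{\F_\phi W'(g)}\sum_{0\ne\xi\in\Z^n}\varphi_0(\xi g)|g|^sdg\\
=\zeta(s)L(s,\Ad\phi)\int_{U_n\backslash G_n}W(g)\overline{W'(g)}\varphi_0(e_ng)|g|^sdg.
\end{multline*}
By Poisson summation, $\int_0^\infty\sum_{\xi\neq0}\varphi_0(t\xi g)|tg|^s\dx t$ has residue $\frac2n$ at $s=1$.

Let $\nu'$ be $\nu$ or $-\bar\nu$, so that $\sigma(\kappa,\nu')\cong\sigma$. Sum the identity over corresponding entries of $W^*(\cdot,\sigma)$ and $W^*(\cdot,\sigma(\kappa,\nu'))$. The last integral becomes $Z(s,\sigma,\sigma(\kappa,\bar\nu'))$, which is $L(s,\sigma\times\tilde\sigma)$ by theorem \ref{thm:Stade}. This is finite at $s=1$ because $|\Re\nu_j|<\frac12$. Taking residues,
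\begin{equation}\label{eq:norm}
\int_\X\Phi^*(g)\,\F_\phi W^*(g,\sigma(\kappa,\nu'))^\dagger dg=\frac n2L(1,\sigma\times\tilde\sigma)L(1,\Ad\phi).
\end{equation}
The case $\nu'=\nu$ completes the proof of theorem \ref{thm:Min}.

\subsection{The cuspidal spectral expansion}

The pairing $\langle f,f'\rangle=\int_{K_n}f\overline{f'}\,dk$ between $\mathcal P(\mu)$ and $\mathcal P(-\bar\mu)$ is $G_n$-invariant. The annihilator $\sigma^\perp$ of $\sigma$ corresponds to the vectors $v$ in the row space of $\Sigma^\tau$ that are orthogonal to $\mathcal V^\tau$. Such a $v$ is a sum of weight vectors, each having, on some block with $n_j=2$, a weight $m$ with $|m|\le\kappa_j-2$ and $m\equiv\kappa_j\pmod2$.

The vector $-\bar\mu$ is $\mu(-\bar\nu)$ with the two coordinates exchanged in each block of size two. By theorem \ref{thm:ext}(1), the exchange in block $j$ multiplies the Jacquet integral of a vector of weight $m$ by
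\begin{equation}\label{eq:ratio}
\lim_{t\to\kappa_j-1}\frac{\GR(1+m+t)}{\GR(1+m-t)}.
\end{equation}
For $m\equiv\kappa_j\pmod 2$ this is finite, and it is zero when $|m|\le\kappa_j-2$. So the Jacquet integral on $\mathcal P(-\bar\mu)$ kills $\sigma^\perp$. The quotient by $\sigma^\perp$ is the Hermitian dual of $\sigma$, which is isomorphic to $\sigma$. Hence the entries of $\widetilde\Phi^\tau$ are cusp forms in $\phi$.

Write $W_f$ for the Jacquet integral of $f$. By Schur's lemma, there is a constant $c$ with
\begin{equation}\label{eq:Schur}
\int_\X\F_\phi W_f\,\overline{\F_\phi W_{f'}}\,dg=c\,\langle f,f'\rangle,\qquad f\in\sigma,\ f'\in\mathcal P(-\bar\mu).
\end{equation}

We compute $c$ on the minimal $K$-type. A summand of $v_\kappa$ containing $e_{p_j-1}+ie_{p_j}$ has weight $-\kappa_j$ on block $j$. Its Jacquet integral at $\mu(\nu')$ vanishes for every $\nu'$. Indeed, in the range of convergence, the integral over the root subgroup of that block is a multiple of $\int(1+ix)^{-\kappa_j}e(-yx)dx=0$, where $y>0$. The one remaining summand has weights $m=\kappa_j$, and for these \eqref{eq:ratio} equals $2^{\kappa_j-1}\pi\GC(\kappa_j)$.

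Now sum \eqref{eq:Schur} over corresponding entries of $v_\kappa f^{\tau_\kappa}(\cdot,\mu)$ and $v_\kappa f^{\tau_\kappa}(\cdot,-\bar\mu)$. Theorem \ref{thm:Whitt} and \eqref{eq:norm} with $\nu'=-\bar\nu$ give
\[ c\,\|v_\kappa\|^2=\frac n2L(1,\Ad\phi)\frac{L(1,\sigma\times\tilde\sigma)}{\prod_{j\ne k}L(1,\sigma_j\times\tilde\sigma_k)}\prod_{n_j=2}\frac{2^{\kappa_j-1}\pi\GC(\kappa_j)}{\frac14\GC(\kappa_j)^2}. \]
Here $L(1,\sigma_j\times\tilde\sigma_j)$ is $\GC(\kappa_j)/\pi$ if $n_j=2$ and $1$ otherwise. Also $\|v_\kappa\|^2=\prod_{n_j=2}2^{\kappa_j+1}$. Therefore $c=\frac n2L(1,\Ad\phi)$.

Finally, let $\tau$ be irreducible, and let $v$ run over an orthonormal basis of $\mathcal V^\tau$. The entries of the rows $v\Phi^\tau$ form a basis of the $\tau$-isotypic part of $\phi$. By \eqref{eq:Schur} and Schur orthogonality, the entries of the rows $c^{-1}(\dim\tau)\,v\widetilde\Phi^\tau$ form the dual basis. Vectors orthogonal to $\mathcal V^\tau$ annihilate $\widetilde\Phi^\tau$, so they do not contribute to the trace in theorem \ref{thm:Spec}. The term indexed by $(\phi,\tau)$ there is thus the orthogonal projection of $F$ onto this isotypic part. Theorem \ref{thm:Spec} now follows from theorem \ref{thm:ext}(3).

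\begin{thebibliography}{99}
\bibitem{Bu} J. Buttcane, \emph{Higher weight on $GL(3)$, II: The cusp forms}, Algebra Number Theory 12 (2018); arXiv:1701.04380.
\bibitem{BuW} J. Buttcane, \emph{Kuznetsov, Petersson and Weyl on $GL(3)$, II: The generalized principal series forms}, Math. Ann. 380 (2021).
\bibitem{CC} S.-Y. Chen and Y. Cheng, \emph{Whittaker functions on $GL_n$ via theta lifting}, arXiv:2602.06315.
\bibitem{Co} J. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $GL_n$}, in Fields Inst. Monogr. 20, AMS, 2004.
\bibitem{FLO} B. Feigon, E. Lapid and O. Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).
\bibitem{GLO} A. Gerasimov, D. Lebedev and S. Oblezin, \emph{Baxter operator and Archimedean Hecke algebra}, Comm. Math. Phys. 284 (2008).
\bibitem{GS} D. Ginzburg and D. Soudry, \emph{Two identities relating Eisenstein series on classical groups}, arXiv:1808.01572.
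\bibitem{Go} D. Goldfeld, \emph{Automorphic forms and $L$-functions for the group $GL(n,\R)$}, Cambridge Univ. Press, 2006.
\bibitem{HIM3} M. Hirano, T. Ishii and T. Miyazaki, \emph{Archimedean zeta integrals for $GL(3)\times GL(2)$}, Mem. Amer. Math. Soc. 278 (2022).
\bibitem{HIM4} M. Hirano, T. Ishii and T. Miyazaki, \emph{Whittaker functions on $GL(4,\R)$ and archimedean Bump--Friedberg integrals}, arXiv:2409.00401.
\bibitem{Hu} P. Humphries, \emph{Archimedean newform theory for $GL_n$}, arXiv:2008.12406.
\bibitem{IM} T. Ishii and T. Miyazaki, \emph{Calculus of archimedean Rankin--Selberg integrals with recurrence relations}, Represent. Theory 26 (2022); arXiv:2006.04095.
\bibitem{IO} T. Ishii and T. Oda, \emph{Calculus of principal series Whittaker functions on $SL(n,\R)$}, J. Funct. Anal. 266 (2014).
\bibitem{IS} T. Ishii and E. Stade, \emph{New formulas for Whittaker functions on $GL(n,\R)$}, J. Funct. Anal. 244 (2007).
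\bibitem{J67} H. Jacquet, \emph{Fonctions de Whittaker associ\'ees aux groupes de Chevalley}, Bull. Soc. Math. France 95 (1967).
\bibitem{J09} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, in Contemp. Math. 489, AMS, 2009.
\bibitem{KV} M. Kashiwara and M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).
\bibitem{LLS} J.-S. Li, D. Liu and B. Sun, \emph{Period relations for Rankin--Selberg convolutions for $GL(n)\times GL(n-1)$}, Compos. Math. 160 (2024).
\bibitem{Mi} T. Miyazaki, \emph{Whittaker functions for generalized principal series representations of $SL(3,\R)$}, Manuscripta Math. 128 (2009).
\bibitem{Sh} J. Shalika, \emph{The multiplicity one theorem for $GL_n$}, Ann. of Math. 100 (1974).
\bibitem{St90} E. Stade, \emph{On explicit integral formulas for $GL(n,\R)$-Whittaker functions}, Duke Math. J. 60 (1990).
\bibitem{St01} E. Stade, \emph{Mellin transforms of $GL(n,\R)$ Whittaker functions}, Amer. J. Math. 123 (2001).
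\bibitem{St02} E. Stade, \emph{Archimedean $L$-factors on $GL(n)\times GL(n)$ and generalized Barnes integrals}, Israel J. Math. 127 (2002).
\bibitem{Sun} B. Sun, \emph{The nonvanishing hypothesis at infinity for Rankin--Selberg convolutions}, J. Amer. Math. Soc. 30 (2017).
\bibitem{V78} D. Vogan, \emph{Gelfand--Kirillov dimension for Harish-Chandra modules}, Invent. Math. 48 (1978).
\bibitem{V86} D. Vogan, \emph{The unitary dual of $GL(n)$ over an archimedean field}, Invent. Math. 83 (1986).
\bibitem{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\end{thebibliography}

\end{document}
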